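# Curvature of Vortex Lines and Non-blowup of 3-D Incompressible Navier–Stokes Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the curvature of the vortex lines alone controls the regularity of 3-D Navier–Stokes flow. We assume no coherence between different vortex lines, no bound on the velocity and no blow-up rate. In particular, a flow whose vortex lines have bounded curvature cannot blow up. We also prove a scale-invariant extension of the Constantin–Fefferman theorem, which involves only the variation of the vorticity along its own lines.

## 1 Introduction

The motion of a viscous incompressible fluid in $\mathbb R^3$ is described by the Navier–Stokes equations

$$u_t+(u\cdot\nabla)u+\nabla p=\Delta u+f,\qquad \nabla\cdot u=0,\qquad u|_{t=0}=u_0. \tag{1.1}$$

A basic problem is to determine what the flow must look like near a singularity. We allow a smooth force, since a blow-up with such a force has recently been announced [19]. The source of possible growth is the stretching term in the equation for the vorticity $\omega=\nabla\times u$:

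$$\omega_t+(u\cdot\nabla)\omega-\Delta\omega=(\omega\cdot\nabla)u+\nabla\times f. \tag{1.2}$$

Constantin and Fefferman [7] proved that there is no blow-up if the direction $\xi=\omega/|\omega|$ is uniformly Lipschitz where $|\omega|$ is large. Beirão da Veiga and Berselli [3] weakened this to $\frac12$-Hölder continuity. They also allowed a Lipschitz constant which is $L^4$ in time. Chae [5] found scale-invariant conditions which combine the smoothness of $\xi$ with the integrability of $|\omega|$.

Under a Type I bound, Giga and Miura [11] showed that any modulus of continuity suffices; see also [2]. Grujić [12] has studied a logarithmic mean oscillation condition at critical point singularities. Lei, Ren and Tian [15] proved regularity, with no Type I assumption, when the large vorticity stays in a fixed double cone.

All these conditions compare the directions of *different* vortex lines. For the Euler equations, Deng, Hou and Yu [8] showed that one can work instead with two quantities attached to a single line: its curvature $\kappa$, and $\nabla\cdot\xi$. Their curvature criterion needs bounds on the velocity. It also uses the transport of vortex lines by the flow, which viscosity destroys. To our knowledge, the following question has remained open.

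> *Can a Navier–Stokes flow blow up while its vortex lines keep bounded curvature?*

We prove that it cannot, and that much weaker hypotheses suffice. Our first result concerns the bending energy $\int|\omega|\kappa^2dx$ of the vortex lines. By an estimate of Constantin [6], this is always $L^1$ in time. We show that there is no blow-up if it is $L^q$ in time for some $q>2$, the value $q=2$ being scale invariant. Our second result is exactly scale invariant and requires no smallness: there is no blow-up if $\int|\omega|(\kappa+|\nabla\cdot\xi|)\,dx$, taken over the region of large vorticity, stays bounded.

The proofs rest on the two observations of [8]. First, since $\nabla\cdot\omega=0$, the geometry of $\xi$ determines how $|\omega|$ varies along a vortex line. Second, the stretching rate is a derivative along the line plus a curvature term. We use the first to bound the vorticity flux, and then pass to a blow-up limit with straight vortex lines.

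The main new step is a rigidity theorem for this limit. If the lines are straight, their total length in a ball is determined by the flow near the boundary sphere. It therefore varies at a bounded rate when the flow is regular there. Viscosity, however, removes length at the rate $\int|\omega||\nabla\xi|^2dx$. So straight lines become parallel at small scales, and the coherence across lines, which earlier work assumes, follows from the equation.

We borrow several tools. Inequality (3.3) is the monotonicity formula for one-dimensional varifolds [1]. Passing from a flux bound to a Type I limit, and working inside a regular shell, follows [15]. Studying $\xi$ through blow-up limits goes back to [11]. The last step of our second proof is the backward uniqueness argument of [9, 10].

Section 2 states the results and discusses examples. Section 3 contains the proofs, except for one energy estimate, which is proved in the Appendix.

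**Notations**

- $\rho=|\omega|$. Where $\rho>0$ we write $\xi=\omega/\rho$, $\partial_s=\xi\cdot\nabla$ and $\partial_s\xi=\kappa n$, with $\kappa=|\partial_s\xi|$. Expressions containing $\xi$ or $\kappa$ are set to zero where $\rho=0$.
- $B_r(x)$ is a ball, and $Q_r(z)=B_r(x)\times(t-r^2,t)$ for $z=(x,t)$. A centre which is the origin, or is clear from the context, is omitted.
- $T<\infty$ is the time of a possible blow-up.
- $C$ is a constant which may depend on $u_0$, $f$, $T$ and the quantities in the hypotheses.

## 2 Main Results and Their Implications

Let $u_0$ be a divergence-free Schwartz field. Let $f$ be smooth on $\mathbb R^3\times[0,T]$, with all derivatives decaying rapidly in $x$. Let $u$ be the solution of (1.1) which lies in $C([0,T);H^k)$ for all $k$. We say that there is *no blow-up at time $T$* if $u$ is bounded on $\mathbb R^3\times[0,T)$. All its Sobolev norms then stay bounded.

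The energy inequality and Constantin's estimate, which we recall in Section 3.2, give

$$\sup_{t<T}\int\big(|u|^2+|\omega|\big)dx+\int_0^T\!\!\int\big(|\nabla u|^2+|\omega||\nabla\xi|^2\big)dx\,dt\le C. \tag{2.1}$$

In particular, the bending energy $W(t)=\int_{\mathbb R^3}|\omega|\kappa^2dx$ belongs to $L^1(0,T)$.

**Theorem 1.** *There is no blow-up at time $T$ if any one of the following holds:*

*(i) $\int_0^TW(t)^q\,dt<\infty$ for some $q>2$;*

*(ii) $\int_0^T\|\kappa(\cdot,t)\|_{L^\infty}^q\,dt<\infty$ for some $q>3$;*

*(iii) $\sup_{t<T}\int|\omega|\,\Phi(\kappa)\,dx<\infty$ for some continuous $\Phi\ge0$ with $\Phi(k)/k\to\infty$ as $k\to\infty$.*

Condition (ii) involves only the derivative of $\xi$ along $\xi$. Even so, it needs less time integrability than the exponent $4$ required in [3] for the full Lipschitz constant. Conditions (i) and (iii) carry the weight $|\omega|$, so they tolerate the large curvatures which occur near zeros of the vorticity.

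**Example 1.** The shear vorticity $\omega=A(x_3)(\cos\vartheta(x_3),\sin\vartheta(x_3),0)$ has $\kappa=0$ and $\nabla\cdot\xi=0$ for all $A$ and $\vartheta$. Its direction can oscillate arbitrarily fast, and need not lie in any double cone. A region with this structure contributes nothing to the quantities in our theorems, although it can violate the geometric hypotheses of [3, 7, 11, 15].

The total curvature $\int|\omega|\kappa\,dx$ is invariant under the scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$, so (iii) misses scale invariance by an arbitrarily small margin. We can remove this margin by adding the second quantity of [8].

**Theorem 2.** *Suppose that for some $\Lambda\ge0$,*

$$\sup_{t<T}\int_{\{|\omega(\cdot,t)|>\Lambda\}}|\omega|\,\big(\kappa+|\nabla\cdot\xi|\big)\,dx<\infty. \tag{2.2}$$

*Then there is no blow-up at time $T$.*

By (3.1) below, the integrand is comparable to $|\partial_s\omega|$. Thus a singularity forces the total variation of the vorticity along its own lines to become unbounded.

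**Example 2.** The hypothesis of Constantin and Fefferman implies $|\nabla\xi|\le C$ on $\{|\omega|>\Lambda\}$. Then (2.2) follows from (2.1), so Theorem 2 contains their criterion.

**Example 3.** In an unforced axisymmetric flow without swirl, the vortex lines are circles. Here $\nabla\cdot\xi=0$ and $\kappa=1/r$, where $r$ is the distance to the axis. The integral in (2.2) is at most $\|\omega/r\|_{L^1}$, which is well known to be nonincreasing. Theorem 2 therefore recovers the classical regularity of these flows, although $\xi$ is discontinuous on the axis.

Two endpoints are not decided here: $q=2$ in (i), and $\Phi(k)=k$ in (iii). The obstacle to the latter is described after the proof of Theorem 2.

## 3 Proofs of Theorem 1 and Theorem 2

We absorb the gradient part of $f$ into the pressure. Then $f$ is divergence free, it is bounded together with its spatial derivatives, and its curl is unchanged. Also $p=R_iR_j(u_iu_j)$, where the $R_i$ are the Riesz transforms. We measure the vorticity flux by the scale-invariant quantity

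$$\Gamma(t)=\sup_{x\in\mathbb R^3,\ r>0}\ \frac1r\int_{B_r(x)}\rho(y,t)\,dy.$$

By (2.1) and the smoothness of $u$, it is bounded on $[0,t_*]$ for each $t_*<T$.

### 3.1 Curvature and magnitude of vorticity

Expanding $\nabla\cdot(\rho\xi)=0$ gives the identity of [8, Lemma 1]:

$$\partial_s\rho=-(\nabla\cdot\xi)\,\rho\qquad\text{where }\rho>0. \tag{3.1}$$

We use it in the following integrated form.

**Lemma 1.** *Let $\omega$ be $C^1$ and divergence free near $\overline{B_R}$. For $\Lambda\ge0$ put $m=(\rho-\Lambda)_+$ and $\sigma_\Lambda=m\,\xi\otimes\xi$. Then $\sigma_\Lambda$ is Lipschitz, and almost everywhere*

$$\nabla\cdot\sigma_\Lambda=m\kappa n-\Lambda\mathbf 1_{\{\rho>\Lambda\}}(\nabla\cdot\xi)\,\xi. \tag{3.2}$$

*Moreover, for $0<r<R$,*

$$\frac1r\int_{B_r}m+\int_{B_R\setminus B_r}m\,\frac{|\xi\times x|^2}{|x|^3}\le\frac1R\int_{B_R}m+\int_{B_R}|\nabla\cdot\sigma_\Lambda|. \tag{3.3}$$

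*Proof.* The tensor $\sigma_\Lambda$ is a Lipschitz function of $\omega$, and its gradient vanishes almost everywhere on its zero set $\{\rho\le\Lambda\}$. On $\{\rho>\Lambda\}$ we have

$$\nabla\cdot\sigma_\Lambda=(\partial_s\rho+m\nabla\cdot\xi)\,\xi+m\kappa n,$$

so (3.1) gives (3.2).

Let $X=x\,\big(1/\max(|x|,r)-1/R\big)$. This field is Lipschitz, vanishes on $\partial B_R$, and satisfies $|X|\le1$ in $B_R$. A direct computation gives

$$\int_{B_R}\sigma_\Lambda:\nabla X=\frac1r\int_{B_r}m-\frac1R\int_{B_R}m+\int_{B_R\setminus B_r}m\,\frac{|x|^2-(\xi\cdot x)^2}{|x|^3}.$$

Integrating by parts on the left proves (3.3). ∎

We write $\sigma=\sigma_0=\rho\,\xi\otimes\xi$, so that $\nabla\cdot\sigma=\rho\kappa n$.

### 3.2 Stretching and shortening of vortex lines

The integral of $\rho$ is the total length of the vortex lines, weighted by flux. The next lemma describes its evolution. Inequality (3.4) is from [6], and (3.5) is the stretching formula of [8], integrated over all lines.

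**Lemma 2.** *Let $0\le\chi\in C_c^\infty(\mathbb R^3)$. Suppose that (1.2) holds near $\operatorname{supp}\chi\times[t_1,t_2]$, and that $u$ and its spatial derivatives are bounded there. Then*

$$\Big[\int\rho\chi\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\rho|\nabla\xi|^2\chi\le\int_{t_1}^{t_2}\!\!\int\Big(\rho\Delta\chi+\rho\,u\cdot\nabla\chi+\chi\,\sigma:\nabla u+\chi|\nabla\times f|\Big), \tag{3.4}$$

*and at each time*

$$\int\chi\,\sigma:\nabla u=-\int\rho\,(u\cdot\xi)\,\partial_s\chi-\int\chi\rho\,\kappa\,(u\cdot n). \tag{3.5}$$

*Proof.* By (1.2), the function $\rho_\epsilon=(\rho^2+\epsilon^2)^{1/2}$ satisfies

$$(\partial_t+u\cdot\nabla-\Delta)\rho_\epsilon+\frac{|\nabla\omega|^2-|\nabla\rho_\epsilon|^2}{\rho_\epsilon}=\frac{\omega}{\rho_\epsilon}\cdot\big((\omega\cdot\nabla)u+\nabla\times f\big).$$

We have $|\nabla\omega|^2-|\nabla\rho_\epsilon|^2\ge\rho^2|\nabla\xi|^2$. Integrate against $\chi$ and let $\epsilon\to0$, using Fatou's lemma on the left. This gives (3.4). Identity (3.5) follows from $\nabla\cdot\sigma=\rho\kappa n$ by integration by parts. ∎

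For our solution, a truncation shows that (3.4) also holds with $\chi=\exp(-\epsilon\sqrt{1+|x|^2})$, $0<\epsilon<1$. Here $\Delta\chi\le\chi$ and $|\nabla\chi|\le1$. Since $|\sigma:\nabla u|\le C|\nabla u|^2$, the energy inequality and Gronwall's lemma give a bound independent of $\epsilon$. Letting $\epsilon\to0$ yields (2.1).

### 3.3 A bound on the vorticity flux

**Lemma 3.** *Under the hypotheses of Theorem 1 or Theorem 2, $\sup_{t<T}\Gamma(t)<\infty$.*

*Proof.* Assume first (2.2) or (iii). In case (iii), take $\Lambda=0$ and note that $\kappa\le C+\Phi(\kappa)$. In both cases (3.2) and (2.1) show that $\|\nabla\cdot\sigma_\Lambda\|_{L^1}\le C$. Let $R\to\infty$ in (3.3), centred at any point $x_0$. Since $\rho\in L^1$, we obtain

$$\sup_{r>0}\frac1r\int_{B_r(x_0)}m+\int_{\mathbb R^3}m\,\frac{|\xi\times(x-x_0)|^2}{|x-x_0|^3}\,dx\le C\qquad(t<T). \tag{3.6}$$

To bound $\Gamma$, use $\rho\le m+\Lambda$ for $r\le1$, and (2.1) for $r\ge1$.

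Now assume (i) or (ii). We will apply (3.3) at well-chosen times, and use Lemma 2 between them. Fix $t_*<T$ and put $M=1+\sup_{t<t_*}\Gamma(t)$. The constants below do not depend on $t_*$ or $M$.

*Step 1: choice of a time scale.* For $r\le1$ we choose a length of time $\tau=\tau(r)$ as follows.

- In case (i), let $a=\min(q,4)$, $\delta=\frac{q-2}{2q+2}$ and $\tau=r^{2+2\delta}M^{-a}$. Then $r\tau^{-1/q}\le Mr^{2\delta}$.
- In case (ii), let $\delta=\frac{q-3}{q+2}$ and $\tau=r^{3+2\delta}$. Then $r\tau^{-1/q}=r^\delta$.

In both cases $0<\delta<1$ and $\tau\le r^{2+2\delta}$. We claim that for every centre, and every interval $I\subset[0,t_*)$ with $|I|\le\tau$,

$$\int_I\!\int_{B_r}\rho\le Mr\tau,\qquad \int_I\!\int_{B_r}\rho|u|^2\le\frac{CMr^{3+2\delta}}{\tau},\qquad \int_I\!\int_{B_{2r}}\rho\kappa^2\le CM\tau r^{2\delta-1}. \tag{3.7}$$

The first bound follows from the definition of $M$. In case (i), the second is (A.2) in the Appendix, and the third follows from $\int_IW\le C\tau^{1-1/q}$. In case (ii), the second is (A.3), and the third follows from

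$$\int_I\!\int_{B_{2r}}\rho\kappa^2\le2Mr\int_I\|\kappa\|_{L^\infty}^2\le CMr\,\tau^{1-2/q}.$$

By (3.7) and the Cauchy–Schwarz inequality,

$$\int_I\!\int_{B_r}\Big(\frac{\rho}{r^3}+\frac{\rho|u|}{r^2}+\frac{\rho\kappa|u|}{r}\Big)\le CMr^\delta. \tag{3.8}$$

If $|I|=\tau$, there is also a time $t'\in I$ at which $\int_{B_{2r}}\rho\kappa^2\le CMr^{2\delta-1}$. At that time,

$$\int_{B_{2r}}\rho\kappa\le CMr^\delta. \tag{3.9}$$

*Step 2: iteration over scales.* Let $\phi$ be smooth and nonincreasing, with $\phi=1$ on $[0,\frac12]$ and $\phi=0$ on $[1,\infty)$. Set

$$\Theta(x,r,t)=\frac1r\int\rho(y,t)\,\phi\Big(\frac{|y-x|}r\Big)dy,\qquad\Theta^*(r)=\sup_{x,\ t<t_*}\Theta(x,r,t).$$

Lemma 2 and (3.8) give

$$\Theta(x,r,t)\le\Theta(x,r,t')+CMr^\delta\qquad\text{if }0\le t-t'\le\tau(r).$$

Next, $\Theta(x,r,t)$ is the integral of $(\lambda r)^{-1}\int_{B_{\lambda r}(x)}\rho$ against the measure $-\lambda\phi'(\lambda)\,d\lambda$, whose mass is at most one. So (3.3), with $\Lambda=0$, gives

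$$\Theta(x,r,t')\le\Theta(x,2r,t')+\int_{B_{2r}(x)}\rho\kappa\,(y,t')\,dy.$$

If $t\ge\tau(r)$, choose $t'\in[t-\tau(r),t]$ as in (3.9). Otherwise choose $t'=0$. We conclude that

$$\Theta^*(r)\le\max\{\Theta^*(2r),\Gamma(0)\}+CMr^\delta.$$

Fix $r_0\le1$. By (2.1), $\Theta^*(2r_0)\le C/r_0$. Summing a geometric series, we get

$$\Theta^*(2^{-k}r_0)\le C/r_0+CMr_0^\delta\qquad(k\ge0).$$

For $r\le r_0/2$ we have $r^{-1}\int_{B_r(x)}\rho\le4\sup_k\Theta^*(2^{-k}r_0)$. Larger balls are controlled by (2.1). Hence

$$M\le C/r_0+CMr_0^\delta.$$

Choosing $r_0$ with $Cr_0^\delta\le\frac12$ bounds $M$ independently of $t_*$. ∎

### 3.4 Blow-up limits with straight vortex lines

We use suitable weak solutions $(v,\pi)$ in the sense of [4, 17]. These are distributional solutions with locally finite energy and dissipation, and with $\pi\in L^{3/2}_{\rm loc}$, which satisfy the local energy inequality. For $z=(x,t)$ put

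$$F(z,r)=\frac1{r^2}\iint_{Q_r(z)}|v|^3,$$

$$N(z,r)=F(z,r)+\frac1r\operatorname*{ess\,sup}_{(t-r^2,t)}\int_{B_r(x)}|v|^2+\frac1r\iint_{Q_r(z)}|\nabla v|^2+\frac1{r^2}\iint_{Q_r(z)}|\pi-\bar\pi|^{3/2},$$

where $\bar\pi(t)$ is the mean over the ball.

Suppose that $\Gamma\le M$ on $[0,T)$, with $M\ge1$. Cut $(t-r^2,t)$ into $\lceil M^2\rceil$ equal intervals and apply (A.1) to each. This gives a constant $N_*$ such that our solution satisfies

$$N((x,t),r)\le N_*\qquad\text{for all }x\in\mathbb R^3,\quad r\le1,\quad r^2\le t\le T. \tag{3.10}$$

Let $\mathcal A$ be the class of unforced suitable weak solutions on $\mathbb R^3\times(-\infty,0)$ with $N(z,r)\le N_*$ for all $r>0$ and all $z\in\mathbb R^3\times(-\infty,0]$. A point, possibly at the final time, is *regular* if the velocity is bounded in a relative neighbourhood of it. Otherwise it is *singular*. We need three standard facts.

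**(F1) $\epsilon$-regularity** [4, 14, 17, 18]. There are $\epsilon_*,\theta,c>0$, depending only on $N_*$, with the following property. Suppose that $N(z,r)\le N_*$, that $F(z,r)<\epsilon_*$, and that the force is divergence free and bounded by $\epsilon_*r^{-3}$. Then $|v|\le c/r$ in $Q_{\theta r}(z)$. In this cylinder, $\nabla^kv$ and $\partial_t\nabla^k(\nabla\times v)$ are bounded in terms of $k$, $r$, $N_*$ and the spatial derivatives of the force.

The usual statement also asks that the pressure term $P$ in $N$ be small. This holds at a smaller radius, by the standard estimate $P(z,\lambda r)\le C\lambda P(z,r)+C\lambda^{-2}F(z,r)$.

**(F2) Partial regularity** [4, 14, 17]. The singular set of $v\in\mathcal A$, including its part at $t=0$, is closed and has zero one-dimensional parabolic Hausdorff measure.

**(F3) Compactness** [14, 17]. Let $v_j$ be a sequence in $\mathcal A$, or a sequence of rescalings

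$$v_j(x,t)=\lambda_ju(x_0+\lambda_jx,\,T+\lambda_j^2t),\qquad\lambda_j\to0, \tag{3.11}$$

of a solution satisfying (3.10). Then a subsequence converges in $L^3(Q_R)$, for every $R$, to an element of $\mathcal A$. In the second case the rescaled forces tend to zero with all their spatial derivatives.

These facts have two consequences. First, $z$ is singular for $v\in\mathcal A$ if and only if $F(z,r)\ge\epsilon_*$ for all $r$. If the origin is singular for every $v_j$ in (F3), it is therefore singular for the limit.

Second, near a regular point of the limit, (F1) applies to $v_j$ for large $j$. So the vorticities and their spatial derivatives converge uniformly there, up to $t=0$ if the point lies at that time. Where the limiting vorticity is nonzero, $\xi$ and $\nabla\xi$ converge as well.

Call $v\in\mathcal A$ *straight* if $\kappa=0$ at every regular point where its vorticity is nonzero. By the second consequence, limits of straight solutions are straight. In the next proof, $\omega,\rho,\xi,\sigma$ refer to the solution under discussion.

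**Lemma 4.** *A straight solution $v\in\mathcal A$ vanishes identically.*

*Proof. Step 1: regular shells.* Let $v$ be any element of $\mathcal A$. By (F2), the radii $|x|\le1$ of the singular points $(x,0)$ form a closed null set. Hence there are $0<r_1<r_2<1$ and $h_0>0$ such that

$$S=\{r_1\le|x|\le r_2\}\times[-h_0,0]$$

consists of regular points. On $S$, the fields $v$, $\omega$ and $\partial_t\omega$ are bounded.

Let $J$ be the set of $t\in(-h_0,0)$ for which $\overline{B_{r_2}}\times\{t\}$ has no singular point. By (F2), $J$ is open and has full measure.

*Step 2: straightness bounds the dissipation.* Now let $v$ be straight. Take $0\le\chi\in C_c^\infty(B_{r_2})$ with $\chi=1$ on $B_{r_1}$. For $t\in J$, Lemma 1 gives $\nabla\cdot\sigma=0$ in $B_{r_2}$. Testing this with the field $\chi(x)\,x$, we find

$$\int\rho\chi\,dx=-\int\sigma:(x\otimes\nabla\chi)\,dx. \tag{3.12}$$

The right side involves only the values of $\omega$ on $S$, and $\sigma$ is a Lipschitz function of $\omega$. So $\int\rho\chi\,dx$ is Lipschitz in $t$, with one constant for all of $J$.

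Apply Lemma 2 on an interval $[t_1,t_2]\subset J$. Since $\kappa=0$, identity (3.5) shows that every term on the right of (3.4) contains a derivative of $\chi$. These terms are supported in $S$ and are bounded. Therefore

$$\int_{t_1}^{t_2}\!\!\int_{B_{r_1}}\rho|\nabla\xi|^2\le C_v\,(t_2-t_1),$$

with $C_v$ independent of the interval. Summing over the components of $J$ gives

$$\int_{-h}^0\int_{B_{r_1}}\rho|\nabla\xi|^2\le C_v\,h\qquad(0<h<h_0). \tag{3.13}$$

*Step 3: the origin is regular.* Suppose that it is singular. By (F3), the rescalings $\lambda v(\lambda x,\lambda^2t)$ converge, along a sequence $\lambda\to0$, to some $w\in\mathcal A$ which is singular at the origin. By (3.13), for fixed $R$ and small $\lambda$ the rescalings satisfy

$$\iint_{Q_R}\rho|\nabla\xi|^2\le\lambda^{-1}C_v(\lambda R)^2\longrightarrow0.$$

Thus $w$ has $\nabla\xi=0$ at every regular point where its vorticity is nonzero.

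Take $S$, $J$ and $r_1$ from Step 1, now for $w$. Let $t\in J$, and let $x\in B_{r_1}$ be a point with $\omega(x,t)\ne0$. Along the vortex line through $x$ the direction $\xi$ is constant, and by (3.1) so is $\rho$. The line therefore meets no zero of $\omega$, and runs straight into the shell. Hence

$$|\omega(x,t)|\le\sup_S|\omega|.$$

The interior estimate for the div–curl system gives

$$\|w\|_{L^\infty(B_{r_1/2})}\le C(r_1)\big(\|\omega\|_{L^\infty(B_{r_1})}+\|w\|_{L^2(B_{r_1})}\big).$$

So $w$ is bounded near the origin, which is a contradiction.

*Step 4: conclusion.* Suppose that $v\not\equiv0$, and choose $z=(x_1,t_1)$ so that $v$ does not vanish almost everywhere in $Q_1(z)$. Then $F(z,r)\ge\epsilon_*$ for all large $r$. Otherwise (F1) would give $|v|\le c/r$ on $Q_1(z)$ for arbitrarily large $r$.

Take a limit of $\lambda v(x_1+\lambda x,\,t_1+\lambda^2t)$ along a sequence $\lambda\to\infty$. This limit is a straight element of $\mathcal A$ with $F(0,r)\ge\epsilon_*$ for all $r$. It is singular at the origin, contrary to Step 3. ∎

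### 3.5 Exclusion of singular points

Suppose that $u$ blows up at time $T$, under the hypotheses of either theorem. By Lemma 3, $\Gamma$ is bounded, so (3.10) holds.

By (2.1), $u\in L^3(\mathbb R^3\times(0,T))$. So (F1) shows that $u$ is bounded for large $|x|$ and $t$ near $T$. Hence there is a singular point $(x_0,T)$, and we may assume $x_0=0$. Let $v\in\mathcal A$ be a limit of the rescalings (3.11). It is singular at the origin.

**Proof of Theorem 1.** For the solution $u$, put

$$K(r)=\frac1{r^2}\iint_{Q_r((0,T))}\rho\kappa.$$

The bound on $\Gamma$ and Hölder's inequality give $K(r)\le Cr^{1/2-1/q}$ in case (i), and $K(r)\le Cr^{1-2/q}$ in case (ii). In case (iii), splitting at a large level $\kappa=L$ gives

$$K(r)\le CLr+C\sup_{k\ge L}\frac{k}{\Phi(k)}.$$

In every case, $K(r)\to0$ as $r\to0$.

For $v_j$, the integral of $\rho\kappa$ over $Q_R$ equals $R^2K(\lambda_jR)$, which tends to zero. Hence $v$ is straight. By Lemma 4 it vanishes, which contradicts its singularity at the origin. ∎

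**Proof of Theorem 2.** Write $\Omega=\nabla\times v$, and let $\xi_v$ and $\kappa_v$ be its direction and curvature.

*Step 1: $v$ is bounded far from the origin.* The integral in (2.2) is scale invariant, and the rescaled threshold $\lambda_j^2\Lambda$ tends to zero. Fatou's lemma on the regular set gives

$$\int_{-h}^0\int_{\mathbb R^3}|\Omega|\kappa_v\le Ch\qquad\text{for all }h>0.$$

Let $z_j=(x_j,t_j)$ with $|x_j|\to\infty$ and $-1\le t_j\le0$. The integral of $|\Omega|\kappa_v$ over $Q_R(z_j)$ then tends to zero for each $R$. So every limit of the translates $v(z_j+\cdot)$ is straight, and is zero by Lemma 4. It follows that $F(z_j,1)\to0$.

By (F1), there is $R_0$ such that $v$ and its spatial derivatives are bounded on $\{|x|\ge R_0\}\times(-1,0)$. Moreover, $\Omega$ and its spatial derivatives extend continuously to $t=0$ there.

*Step 2: $\Omega(x,0)=0$ for $|x|>R_0$.* Let $G$ be the open set of $x$ for which $(x,T)$ is a regular point of $u$. As $t\to T$, $\omega(\cdot,t)$ converges in $C^1_{\rm loc}(G)$. For this limit define

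$$H=\mathbf 1_{\{\rho>\Lambda\}}\,\rho\,|\nabla\cdot\xi|+(\rho-\Lambda)_+\frac{|\xi\times x|^2}{|x|^3}.$$

By (2.2), (3.6) and Fatou's lemma, $H\in L^1(G)$.

Suppose that $\Omega(\cdot,0)$ has no zero on some closed ball $B\subset\{|x|>R_0\}$. For large $j$ we have $\lambda_jB\subset G$, and the rescaled final vorticities converge to $\Omega(\cdot,0)$ in $C^1(B)$. A change of variables gives

$$\int_B|\Omega|\Big(|\nabla\cdot\xi_v|+\frac{|\xi_v\times x|^2}{|x|^3}\Big)\Big|_{t=0}dx=\lim_{j\to\infty}\int_{\lambda_jB}H\,dx=0,$$

because $H$ is integrable and $|\lambda_jB|\to0$. Thus $\xi_v=\pm x/|x|$ and $\nabla\cdot\xi_v=0$ in $B$. This is impossible, since $\nabla\cdot(x/|x|)=2/|x|$.

*Step 3: backward uniqueness.* We use two results from [9, 10]. They concern bounded solutions of

$$|\partial_t\Omega-\Delta\Omega|\le C\big(|\Omega|+|\nabla\Omega|\big) \tag{3.14}$$

for which $\partial_t\Omega$, $\nabla\Omega$ and $\nabla^2\Omega$ are locally square integrable.

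- A solution on $\{|x|>R_0\}\times(-1,0]$ which vanishes at $t=0$ vanishes identically.
- A solution on a cylinder $B\times I$ which vanishes on $B'\times I$, for some ball $B'\subset B$, vanishes on $B\times I$.

By the vorticity equation, (3.14) holds wherever $v$ and $\nabla v$ are bounded. Steps 1 and 2 and the first result give $\Omega=0$ on $\{|x|>R_0\}\times(-1,0)$.

By (F2), almost every $t\in(-1,0)$ lies in an open interval $I$ such that $\overline{B_{2R_0}}\times\overline I$ consists of regular points. The second result gives $\Omega=0$ on $B_{2R_0}\times I$.

Hence $v(\cdot,t)$ is harmonic for almost every $t\in(-1,0)$. Its local $L^2$ bound then makes $v$ bounded near the origin. This contradiction proves Theorem 2. ∎

**Remark.** If $\Lambda=0$, the bound on $\nabla\cdot\xi$ is used only in Step 2. Suppose that only the total curvature $\int|\omega|\kappa\,dx$ is bounded. The proof then shows that every blow-up limit at a singular point has a final vorticity which, outside a ball, is radial and not identically zero. We do not know how to exclude such a limit.

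## Appendix. Estimate of the Local Energy by the Vorticity Flux

Bounds on scale-invariant norms are known to imply Type I bounds; see [15]. For Theorem 1(i) we need a nearly quadratic dependence on the flux.

**Lemma 5.** *Let $2<a\le4$, $M\ge1$ and $t_*\le T$, and suppose that $\Gamma\le M$ on $[0,t_*)$. For every ball $B_r$ with $r\le1$, and every interval $I\subset[0,t_*)$ with $|I|\le r^2/M^2$,*

$$\frac1r\sup_I\int_{B_r}|u|^2+\frac1r\int_I\!\int_{B_r}|\nabla u|^2+\frac1{r^2}\int_I\!\int_{B_r}\big(|u|^3+|p-\bar p|^{3/2}\big)\le CM^a, \tag{A.1}$$

$$\int_I\!\int_{B_r}\rho|u|^2\le CM^{a+1}r. \tag{A.2}$$

*In addition,*

$$\int_0^{t_*}\!\!\int_{\mathbb R^3}\rho|u|^2\le CM. \tag{A.3}$$

*The constants may depend on $a$, but not on $M$ or $t_*$.*

*Proof.* Let $\mathcal M$ be the Hardy–Littlewood maximal operator. Following Hedberg [13], split the Biot–Savart integral at distance $h$ and sum over dyadic shells. This gives

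$$|u(y)|\le Ch\,\mathcal M(\rho\mathbf 1_{B_h(y)})(y)+CM/h\qquad(h>0). \tag{A.4}$$

Optimizing in $h$ yields $|u|^2\le CM\,\mathcal M\rho$. Hence $\int\rho|u|^2\le CM\|\omega\|_{L^2}^2$, and (A.3) follows from (2.1).

For the other estimates, rescale so that $r=1$. The bound $M$ is unchanged, and the rescaled data and force are bounded by $C$. Call a subinterval of the rescaled time interval *short* if its length is at most $M^{-2}$. Put

$$E=1+\sup_{x,\ I\text{ short}}\int_I\!\int_{B_1(x)}|\nabla u|^2.$$

This is finite by (2.1).

*Velocity.* Optimizing (A.4) over $h\le1$ gives

$$|u|^2\le CM^2+CM\,\mathcal M(\rho\mathbf 1_{B_2(x)})\qquad\text{on }B_1(x).$$

Let $2<b\le4$. Use the maximal theorem in $L^{b/2}$, and interpolate $\rho$ between $L^1$ and $L^2$ on $B_2(x)$. We get

$$\int_{B_1(x)}|u|^b\le C_bM^2\big(M+\|\omega\|_{L^2(B_2(x))}\big)^{b-2}.$$

On a short interval the measure $M^2dt$ has mass at most one. Hölder's inequality therefore gives

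$$M^2\int_I\!\int_{B_1(x)}|u|^b\le C_bM^bE^{(b-2)/2}.$$

We take $b=a$, followed by Hölder's inequality, and then $b=3$ and $b=4$:

$$M^2\!\int_I\!\int_{B_1(x)}|u|^2\le CM^2E^{1-2/a},\quad\int_I\!\int_{B_1(x)}|u|^3\le CME^{1/2},\quad\int_I\!\int_{B_1(x)}|u|^4\le CM^2E. \tag{A.5}$$

By covering, the same bounds hold on $B_4(x)$.

*Pressure.* We use the usual local decomposition [16]. On $B_2(x)$ write $p=p_1+p_2$, with $p_1=R_iR_j(u_iu_j\mathbf 1_{B_4(x)})$. Then

$$\|p_1\|_{L^{3/2}}\le C\|u\|_{L^3(B_4(x))}^2,\qquad\operatorname*{osc}_{B_2(x)}p_2\le C\int_{|y-x|>4}\frac{|u(y)|^2}{|y-x|^4}\,dy.$$

The last weight is integrable. So Hölder's inequality, a covering by unit balls and (A.5) give

$$\int_I\!\int_{B_2(x)}|p-\bar p|^{3/2}\le C\sup_y\int_I\!\int_{B_1(y)}|u|^3\le CME^{1/2}. \tag{A.6}$$

*Energy.* Let $I$ be short, with left endpoint $t_1$. If $t_1\ge M^{-2}$, the first bound in (A.5) provides $t_0\in[t_1-M^{-2},t_1]$ with

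$$\int_{B_2(x)}|u(y,t_0)|^2dy\le CM^2E^{1-2/a}.$$

If $t_1<M^{-2}$, the same holds with $t_0=0$.

Take $0\le\psi\in C_c^\infty(B_2(x))$ with $\psi=1$ on $B_1(x)$. For $t\in I$, the local energy identity reads

$$\Big[\int|u|^2\psi\Big]_{t_0}^t+2\int_{t_0}^t\!\int|\nabla u|^2\psi=\int_{t_0}^t\!\int\Big(|u|^2\Delta\psi+\big(|u|^2+2(p-\bar p)\big)u\cdot\nabla\psi+2\psi f\cdot u\Big).$$

The interval $[t_0,t]$ is a union of two short intervals. By (A.5) and (A.6), after taking the supremum over $x$ and $I$,

$$E+\sup_{x,t}\int_{B_1(x)}|u|^2\le C\big(M^2E^{1-2/a}+ME^{1/2}\big).$$

Hence $E\le CM^a$, and the right side is at most $CM^a$. Together with (A.5) and (A.6), this proves (A.1). Finally, the Cauchy–Schwarz inequality and the last bound in (A.5) give

$$\int_I\!\int_{B_1(x)}\rho|u|^2\le CME\le CM^{a+1}.$$

Scaling back proves (A.2). ∎
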